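# Integrable mechanical systems without polynomial integrals, by way of Brjuno's A condition

Claude

*Autonomous unpublished manuscript*

**Résumé.** On construit des systèmes mécaniques naturels, à niveaux d'énergie compacts, qui sont analytiquement intégrables sur tout l'espace des phases et n'ont aucune intégrale non triviale polynomiale en les impulsions.

**Abstract.** In every dimension $n\ge2$, we construct a real analytic Hamiltonian of the form "kinetic plus potential energy", with compact energy levels, which is Liouville integrable by integrals analytic on the whole phase space, but has no non trivial integral polynomial in the momenta. The main step is local. For any analytic metric, a potential well with Brjuno frequencies can be corrected by an analytic potential so that Brjuno's A condition holds and the normalization converges.

## 1. Introduction

We study the first integrals of natural systems, i.e. of real analytic Hamiltonians

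$$H(x,p)=T(x,p)+V(x),\qquad T(x,p)=\frac12\sum_{i,j}g^{ij}(x)p_ip_j, \tag{1.1}$$

where $g$ is a Riemannian metric on a manifold of dimension $n\geq 2$. An integral is called *polynomial* if it is a polynomial in $p$ with real analytic coefficients, and *trivial* if it is a polynomial in $H$.

The classical integrable systems have polynomial integrals, and the search for new ones has mostly been a search for such integrals (see [Wh], [Ko]). For $V=0$ nothing is lost, since the homogeneous components in $p$ of an analytic integral are integrals. This argument fails when there is a potential. It is an old question, discussed in particular by Kozlov [Ko], whether a system (1.1) with an analytic integral independent of $H$ must have a non trivial polynomial one.

The interesting case is that of compact energy levels. When orbits escape to infinity, asymptotic velocities can provide integrals [GZ], and Hietarinta [Hi] found explicit transcendental integrals for some unbounded motions. With compact levels no counterexample seems to be known, even in a neighborhood of a minimum of $V$.

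Near such a minimum, integrability follows from the convergence of the normalization. Rüssmann [Ru] and Brjuno [Br] proved convergence under an arithmetical condition together with the A condition, which asks the formal normal form to be a scalar multiple of the linear part. Chavaudret [Ch], building on Stolovitch [St], extended this to vector fields with an invariant torus. Her proof rests on the fact that all partial normal forms inherit the A condition. The homological operator of a Newton method is then a multiple of the unperturbed one plus an operator of square zero, and no new small divisor appears.

In these works the A condition is a hypothesis. One can also try to enforce it by modifying the system. Gallavotti [Ga] proposed doing so with counterterms depending on the actions, which do not preserve the class (1.1). Treschev [Tr1, Tr2] did it formally for billiards, determining the even coefficients of the boundary from an averaged equation, and noted that the resulting integrals would not be polynomial. Wang and Zhang [WZ] ran a Newton method on his problem and obtained Gevrey estimates, the obstacle being the inversion of the averaged equation.

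Here we use the Newton method of [Br], [St], [Ch], restoring the A condition at each step by a change of the potential alone. This gives a negative answer to the question above.

**Theorem 1.1.** *For every $n\ge2$ there exist on $\mathbb R^n$ a real analytic Riemannian metric and a real analytic potential, tending to $+\infty$ at infinity, such that:*

1. *the system (1.1) has $n$ integrals which are real analytic on all of $T^*\mathbb R^n$, in involution, and independent on a dense open set;*
2. *all its polynomial integrals are trivial.*

It will be deduced from a local statement, in which the metric is prescribed.

**Theorem 1.2.** *Let $T+V_0$ be a natural Hamiltonian near $0\in\mathbb R^n$, $n\geq 2$, such that $V_0(0)=0$ is a non degenerate minimum whose frequencies $\omega$ satisfy Brjuno's condition (Assumption 1 below). Let $h=\frac12\sum_j\omega_j(x_j^2+p_j^2)$ and let $F(t)=t+O(t^2)$ be real analytic. Then there is a real analytic germ $V=V_0+O(|x|^4)$ such that:*

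1. *$T+V$ is conjugate to $F(h)$ near the origin by a real analytic symplectic map;*
2. *all polynomial integrals of $T+V$ defined near $x=0$ are trivial.*

**Remark:** Theorem 1.2 applies to the Euclidean metric. It also applies to metrics without non trivial Killing tensors, which are generic [KM], and for which no potential is polynomially integrable. In Theorem 1.1 the flow is complete, but the metric is not. The question remains open on closed configuration manifolds.

Section 4 shows that polynomial integrals are destroyed by perturbations of high order. Section 5 contains the main new ingredient: by reversibility, the averaged equation can be inverted with an arbitrarily small loss of domain (Proposition 5.2). Both theorems are then derived from an iteration step, which is proved in Section 6. The passage from Theorem 1.2 to Theorem 1.1 is an instance of the coupling constant metamorphosis of [HGDR].

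## 2. Notations and general definitions

### 2.1 Topological setting

We write $z=(x,p)$. For vectors $|\cdot|$ is the Hermitian norm, and for multi-indices it is the $\ell^1$ norm. Let $B_r=\{z\in\mathbb C^{2n}:|z|<r\}$ and $|f|_r=\sup_{B_r}|f|$. A bound on $|f|_r$, for a germ $f$, includes the assertion that $f$ extends holomorphically to $B_r$. For a map with $f(0)=0$, set

$$\|f\|_r=\max_{0\le i\le 2n+2}r^{i-1}|D^if|_r .$$

This is the $C^{2n+2}$ norm of $f(r\,\cdot)/r$ on $B_1$. By the Schwarz lemma it is non decreasing in $r$.

The letter $C$ denotes constants, possibly in exponents, which depend only on $n,\omega,F$ and may change from line to line.

### 2.2 Formal aspects

A power series has *order* $m$ if it has no term of degree less than $m$. Its homogeneous part of degree $j$ is denoted by $f_j$. Let $\mathcal P_l$ be the space of real formal series in $(x,p)$ of degree at most $l$ in $p$. Let $\mathcal H_\mu$ be the space of real homogeneous polynomials of degree $\mu$ in $x$.

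The Poisson bracket is $\{f,f'\}=\partial_xf\cdot\partial_pf'-\partial_pf\cdot\partial_xf'$, and $\iota(x,p)=(x,-p)$.

### 2.3 Resonances

For $\theta\in\mathbb T^n$, let $R_\theta$ be the rotation of angle $\theta_j$ in each plane $(x_j,p_j)$. It is unitary, so it preserves $B_r$. The *resonant part* of $f$ is its average

$$[f]=\int_{\mathbb T^n}f\circ R_\theta\,d\theta ,$$

where $d\theta$ has mass one. We call $f$ *resonant* if $f=[f]$.

A resonant series is a series in the actions $I_j=\frac12(x_j^2+p_j^2)$. It is therefore determined by its restriction to $p=0$, which is even in each $x_j$, and also by its restriction to $x=0$. In particular, a non zero resonant homogeneous polynomial of degree $d$ has degree $d$ in $p$.

## 3. Setting and arithmetical condition

After a linear change of the variable $x$, the quadratic part of $T+V_0$ is $h$. Let

$$Lf=\{f,h\}=\sum_j\omega_j(p_j\partial_{x_j}-x_j\partial_{p_j})f .$$

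On functions such that $f\circ R_\theta=e^{i\langle k,\theta\rangle}f$, the operator $L$ is the multiplication by $-i\langle k,\omega\rangle$.

**Assumption 1.** One has $\langle k,\omega\rangle\ne0$ for all $k\in\mathbb Z^n\setminus\{0\}$, and

$$\sum_{j\ge0}2^{-j}\ln\Omega(2^j)<\infty,\qquad \Omega(m)=\max\Big(1,\max_{0<|k|\le m}|\langle k,\omega\rangle|^{-1}\Big).$$

Every Diophantine vector satisfies this assumption. Under it, the kernel of $L$ consists of the resonant series.

**Remark:** The Hamiltonian vector field of $F(h)$ is $F'(h)X_h$, so $F(h)$ satisfies the A condition. Up to sign, its bracket with $X_Y$ is

$$X_{F'(h)LY}=F'(h)X_{LY}+F''(h)(LY)X_h .$$

These two terms are the operators $\mathcal D$ and $\mathcal N$ of [Ch]. On Hamiltonians, inverting their sum amounts to dividing by $F'(h)$ and then inverting $L$.

## 4. Formal obstruction to polynomial integrals

**Lemma 4.1.** *Let $2\le d\le l$ and $\mu>2l$. Let $Q$ be a real resonant homogeneous polynomial of degree $d$ which is not a multiple of a power of $h$. Then*

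$$\{w\in\mathcal H_\mu:\{Q,w\}\in L\mathcal P_l\}$$

*has codimension at least $\mu-d+1$ in $\mathcal H_\mu$.*

**Proof:** Write $L=L_+-L_-$, where $L_+=\sum\omega_jp_j\partial_{x_j}$ raises the degree in $p$ by one and $L_-$ lowers it by one.

The operator $L_+$ is injective on polynomials of bidegree $(a,b)$ in $(x,p)$ when $a>b$. Indeed, in the variables $v_j=\omega_jp_j$ one has $L_+=v\cdot\partial_x$. Its adjoint for the Fischer scalar product is $L_+^*=x\cdot\partial_v$, and $[L_+^*,L_+]=a-b$ on this space. Hence $\|L_+\Psi\|^2\ge(a-b)\|\Psi\|^2$.

Suppose that $\{Q,w\}=L\Psi$ with $\Psi\in\mathcal P_l$. We may take $\Psi$ homogeneous, of degree $d+\mu-2>2l$. The left-hand side has degree at most $d-1$ in $p$. By the injectivity just proved, $\Psi$ has degree at most $d-2$ in $p$. Let $\Psi'$ be its part of degree $d-2$ in $p$, and let $Q^0(p)=Q(0,p)$. The terms of degree $d-1$ in $p$ give

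$$L_+\Psi'=-\nabla Q^0(p)\cdot\nabla w(x). \tag{4.1}$$

Let $\Sigma$ be a real matrix such that $\mathrm{diag}(\omega)\Sigma$ is antisymmetric. In (4.1), replace each monomial $p^\alpha$ by the operator $(\Sigma\partial_x)^\alpha$, acting on its coefficient. The left-hand side becomes zero, therefore

$$P(\partial_x)w=0,\qquad\text{where } P(y)=y\cdot\nabla Q^0(\Sigma y).$$

There is a choice of $\Sigma$, independent of $w$, with $P\neq0$. Otherwise $y\cdot\nabla Q^0(p)=0$ whenever $\sum\omega_jp_jy_j=0$, because for $y\neq0$ every such $p$ is of the form $\Sigma y$. Then $Q^0$ would be constant on the ellipsoids $h(0,p)=\text{const}$, which are connected, and $Q$ would be a multiple of a power of $h$.

Finally, $P(\partial_x):\mathcal H_\mu\to\mathcal H_{\mu-d}$ is onto, since its adjoint is the multiplication by $P$. As $n\geq2$, one has $\dim\mathcal H_{\mu-d}\ge\mu-d+1$. $\Box$

**Proposition 4.2.** *Let $l\geq 2$ and $\mu\ge\mu(l):=l+\binom{2n+l}{l}$. Let $H^0$ be a natural Hamiltonian with quadratic part $h$ and no terms of lower degree. For almost every $w\in\mathcal H_\mu$ the following holds: if $H$ is natural and has the same $\mu$-jet as $H^0+w$, then every formal integral $K\in\mathcal P_l$ of $H$ is a polynomial in $H$.*

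**Proof:** The lowest homogeneous part $K_d$ of a non zero integral $K\in\mathcal P_l$ is resonant, so $d\le l$. If $K_d=ch^{d/2}$, subtract $cH^{d/2}$, which belongs to $\mathcal P_l$, and start again. If $K$ is not a polynomial in $H$, we arrive in this way at an integral for which $2\le d\le l$ and $K_d$ is not a multiple of a power of $h$. Let $\kappa$ be its $l$-jet.

In degree $j$, the equation $\{K,H\}=0$ reads

$$LK_j+\sum_{i=3}^{j+2-d}\{K_{j+2-i},H_i\}=0. \tag{4.2}$$

For $j>l$, the operator $L$ is injective on the homogeneous elements of degree $j$ of $\mathcal P_l$. Fix linear left inverses. For $l<j<d+\mu-2$, equation (4.2) then expresses $K_j$ as a linear function of $\kappa$, depending only on $d$ and $H^0_3,\dots,H^0_{\mu-1}$. For $j=d+\mu-2$ it gives

$$\{\kappa_d,w\}+\Lambda_d(\kappa)\in L\mathcal P_l, \tag{4.3}$$

where $\Lambda_d$ is a linear map depending only on $d$ and $H^0$.

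For each $d$, the pairs $(\kappa,w)$ satisfying (4.3), with $\kappa$ as above, form a semialgebraic set. The jet $\kappa$ varies in a space of dimension $\binom{2n+l}{l}$. By Lemma 4.1, the fiber over each $\kappa$ has codimension at least $\mu-l+1>\binom{2n+l}{l}$ in $\mathcal H_\mu$. So the projection of this set to $\mathcal H_\mu$ has positive codimension, hence measure zero. $\Box$

## 5. Analytic normal form

### 5.1 Preliminary observations

In this subsection $\xi:B_r\to\mathbb C^n$ is a real holomorphic map such that

$$\xi(0)=0,\qquad \xi\circ\iota=\xi,\qquad\|\xi-x\|_r\le\varepsilon. \tag{5.1}$$

Here $\varepsilon>0$ is a small constant depending only on $n$, which is fixed by the next two proofs. Let $\Delta(x)=\xi(x,0)$. The first lemma says that the image of a ball under $\xi$ is already the image of its slice $p=0$.

**Lemma 5.1.** *Let $r=1$. There is a holomorphic map $\eta:B_1\to\mathbb C^n$ such that $\xi=\Delta\circ\eta$, $|\eta(z)|\le|z|$, and*

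$$\eta_j=x_j+\sum_{k,l}p_kp_l\,b_{jkl}(x,p),$$

*where the derivatives of the $b_{jkl}$ up to order $2n$ are bounded by $C\varepsilon$ on $B_1$.*

**Proof:** Since $\xi$ is even in $p$, one has $|\xi(z)-\Delta(x)|\le C\varepsilon|p|^2$. For $z\in B_1$,

$$|z|-|x|=\frac{|p|^2}{|z|+|x|}\ge\frac{|p|^2}2 \qquad (z\ne0).$$

So the closed ball of center $x$ and radius $|p|^2/2$ in $\mathbb C^n$ lies in $\{|y|\le|z|\}$. On this ball, the map $y\mapsto y-\Delta(y)+\xi(z)$ is $C\varepsilon$-Lipschitz and moves the center by at most $C\varepsilon|p|^2$. It therefore has a fixed point $\eta(z)$ there.

The map $\Delta$ is injective on the unit ball, with invertible differential, so $\eta=\Delta^{-1}\circ\xi$ is holomorphic. Differentiating $\Delta\circ\eta=\xi$ gives $\|\eta-x\|_1\le C\varepsilon$. The map $\eta-x$ is even in $p$ and vanishes for $p=0$. Taylor's formula in $p$, with integral remainder, gives the $b_{jkl}$. $\Box$

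**Proposition 5.2.** *Assume (5.1). There is a linear map $N\mapsto\gamma$, from real resonant germs to real analytic germs of functions of $x$, such that $[\gamma\circ\xi]=N$, and $\gamma$ has order $m$ whenever $N$ does. Moreover, for $0<r'\le r$ and $0<\sigma\le1$,*

$$|\gamma\circ\xi|_{r'e^{-\sigma}}\le C\sigma^{-C}|N|_{r'}.$$

**Proof:** *Step 1: formal solution.* Let $\eta=\Delta^{-1}\circ\xi$. For $\tau\in\mathbb C$ and a series $\phi(\rho)$ in $n$ variables, even in each of them, set

$$\mathcal A_\tau\phi(\rho)=\big[\phi\big(x+\tau(\eta-x)\big)\big](\rho,0).$$

This series is again even in each variable. Let $\langle a\rangle=\prod_j(1+a_j)^{1/2}$. For $a\in2\mathbb N^n$ one has $\mathcal A_0\rho^a=\alpha_a\rho^a$, where

$$\alpha_a=\int_{\mathbb T^n}\prod_j\cos^{a_j}\theta_j\,d\theta,\qquad C^{-1}\le\alpha_a\langle a\rangle\le C .$$

Since $\eta-x$ has order 2, the difference $\mathcal A_\tau\rho^a-\mathcal A_0\rho^a$ has order $|a|+1$. So the equation $\mathcal A_1\phi=N(\cdot,0)$ has a unique formal solution $\phi$. It is real, linear in $N$, and has the order of $N$. Put $\gamma=\phi\circ\Delta^{-1}$. Then $\gamma\circ\xi=\phi\circ\eta$, and $[\gamma\circ\xi]=N$.

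This construction commutes with dilations, so we may assume that $r'e^{-\sigma/2}=1$.

*Step 2: norms.* Let $B^+=\{\rho\in[0,\infty)^n:|\rho|<1\}$, $\nu_a=\int_{B^+}\rho^ad\rho$ and $\bar\nu_a=\sup_{B^+}\rho^a$. Then

$$C^{-1}(1+|a|)^{-n}\bar\nu_a\le\nu_a\le C\bar\nu_a. \tag{5.2}$$

For the lower bound, integrate over $(1-t)\rho^*+tB^+$, where $\rho^*$ maximizes $\rho^a$ on the closure of $B^+$ and $t=1/(1+|a|)$.

For a series $f=\sum_a f^{(a)}\rho^a$, define

$$\|f\|_{\mathcal X}=\sum|f^{(a)}|\nu_a,\qquad\|f\|_{\mathcal Y}=\sum|f^{(a)}|\nu_a\langle a\rangle,\qquad\|f\|_{\mathcal M}=\sum|f^{(a)}|\bar\nu_a\langle a\rangle .$$

Since $\nu_{a+a'}\le\nu_a\bar\nu_{a'}$ and $\langle a+a'\rangle\le\langle a\rangle\langle a'\rangle$,

$$\|ff'\|_{\mathcal Y}\le\|f\|_{\mathcal Y}\|f'\|_{\mathcal M}. \tag{5.3}$$

On the unit ball of $\mathbb C^n$, Cauchy's inequality gives $|f^{(a)}|\bar\nu_a\le\sup|f|$. Applying it to $(1+\rho\cdot\partial_\rho)^{2n}f$ and summing over $a$, one obtains

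$$\|f\|_{\mathcal M}\le C\|f\|_{C^{2n}}. \tag{5.4}$$

Let $\mathcal X$ and $\mathcal Y$ be the Banach spaces of series, even in each variable, defined by the first two norms. By Step 1, $\mathcal A_0:\mathcal X\to\mathcal Y$ is an isomorphism.

*Step 3: a uniform bound.* We claim that, for some constant $C'$ depending only on $n$,

$$\|\mathcal A_\tau\rho^a\|_{\mathcal Y}\le C\nu_a\qquad\text{for }|\tau|\le\frac1{C'\varepsilon}. \tag{5.5}$$

Fix $\theta$, and write $c_j=\cos\theta_j$, $s_j=\sin\theta_j$. The series $\mathcal A_\tau\rho^a$ is the average in $\theta$ of

$$\Pi=\prod_j\Big(c_j\rho_j+\tau\sum_{k,l}s_ks_l\rho_k\rho_l\,b_{jkl}(c\rho,s\rho)\Big)^{a_j},$$

where products of vectors are taken componentwise. Let $\lambda=1/(48n^2)$. By Lemma 5.1 and (5.4), $\|\tau b_{jkl}(c\rho,s\rho)\|_{\mathcal M}\le\lambda$ if $C'$ is large enough. Expanding the product and using (5.3), one gets $\|\Pi\|_{\mathcal Y}\le\|M\|_{\mathcal Y}$, where

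$$M(\rho)=\prod_j\Big(|c_j|\rho_j+\lambda\big(\textstyle\sum_k|s_k|\rho_k\big)^2\Big)^{a_j}.$$

Let $t_j=e^{1/(2+2a_j)}\in[1,2]$. The inequality $1+a'_j\le(1+a_j)e^{a'_j/(1+a_j)}$ gives $\langle a'\rangle\le\langle a\rangle t^{a'}$ for all $a'$. Since $M$ has non negative coefficients and $t^a\le e^{n/2}$,

$$\|M\|_{\mathcal Y}\le\langle a\rangle\int_{B^+}M(t\rho)\,d\rho\le C\langle a\rangle\int_{B^+}\prod_j\big(|c_j|\rho_j+4n\lambda q(\rho)\big)^{a_j}d\rho ,$$

where $q(\rho)=\sum_ks_k^2\rho_k^2$.

Let $\beta_j=1-s_j^2/4\in[\frac34,1]$. Then $|c_j|\le\beta_j^2$, hence

$$|c_j|\rho_j+4n\lambda q\le\beta_jy_j(\rho),\qquad y_j(\rho):=\beta_j\rho_j+\frac{q(\rho)}{8n}.$$

On $B^+$ one has $|\beta\rho|^2\le|\rho|^2-q/4$, so $|\beta\rho|\le|\rho|-q/8$. Thus $y$ maps $B^+$ into itself. The map $\rho\mapsto y(\rho)-\beta\rho$ is $\frac14$-Lipschitz on $B^+$, so $|y(\rho)-y(\rho')|\ge\frac12|\rho-\rho'|$. The change of variables $\rho\mapsto y$ therefore gives $\int_{B^+}y^ad\rho\le2^n\nu_a$, and

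$$\|\Pi\|_{\mathcal Y}\le C\nu_a\langle a\rangle\prod_je^{-a_j\sin^2\theta_j/4}.$$

The average in $\theta$ of the last product is at most $C/\langle a\rangle$. This proves (5.5).

*Step 4: inversion.* The map $\tau\mapsto\mathcal A_\tau\rho^a$ is polynomial. By (5.5) and the Schwarz lemma, $\|\mathcal A_1\rho^a-\mathcal A_0\rho^a\|_{\mathcal Y}\le C\varepsilon\nu_a$. As $\mathcal X$ is a weighted $\ell^1$ space, this means that $\|\mathcal A_1-\mathcal A_0\|_{\mathcal X\to\mathcal Y}\le C\varepsilon$. For $\varepsilon$ small, $\mathcal A_1$ is thus an isomorphism, with $\|\mathcal A_1^{-1}\|\le C$.

Cauchy's inequality on the ball of radius $r'=e^{\sigma/2}$ gives $\|N(\cdot,0)\|_{\mathcal Y}\le C\sigma^{-C}|N|_{r'}$. By uniqueness of the formal solution, $\|\phi\|_{\mathcal X}\le C\sigma^{-C}|N|_{r'}$. By (5.2), $\phi$ is bounded by $C\sigma^{-C}|N|_{r'}$ on the ball of radius $e^{-\sigma/2}=r'e^{-\sigma}$. Since $|\eta(z)|\le|z|$, the same bound holds for $\phi\circ\eta$ on $B_{r'e^{-\sigma}}$. $\Box$

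### 5.2 Proof of Theorem 1.2

A pair $(V,\Phi)$ of real analytic germs is *admissible* if $V-V_0$ is a function of $x$ of order 4, and $\Phi$ is symplectic, tangent to the identity, and commutes with $\iota$. Its *error* is

$$E=(T+V)\circ\Phi-F(h),$$

which is even in $p$. The $x$-component of $\Phi$ is denoted by $\xi$. It satisfies (5.1) as soon as $\|\Phi-\mathrm{Id}\|_r\le\varepsilon$.

#### 5.2.1 Sequences of parameters

Choose $r_*>0$ and $C_0$ such that $F(h)$ is holomorphic on $B_{r_*}$, with $|F'(h)|\ge\frac12$ and $|F(h(z))|\le C_0|z|^2$ there. Let $C_1=9(2C_0+1)+1$ and

$$\delta(m)=\frac{\ln\big(C_2m^{C_2}\Omega(2m)\big)}{m-2},$$

where $C_2\geq1$ is a constant fixed in Section 6.2. Set

$$m_k=2^k+2,\qquad r_{k+1}=r_ke^{-\delta(m_k)-4/m_k}.$$

Thus $m_0=3$, $m_{k+1}=2m_k-2$ and $\sum m_k^{-2}<1$. By Assumption 1, for any $r_0>0$ the sequence $(r_k)$ has a limit $r_\infty>0$.

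#### 5.2.2 Iteration step

The following statement is proved in Section 6.

**Proposition 5.3.** *Let $m\ge3$ and $0<r\le r_*$. Let $(V,\Phi)$ be an admissible pair whose error $E$ has order $m$, with*

$$\|\Phi-\mathrm{Id}\|_r\le\varepsilon,\qquad|E|_r\le C_1r^2 .$$

*Let $\gamma$ be given by Proposition 5.2 for $N=-[E]$, and let $r_+=re^{-\delta(m)-4/m}$. Then there is an admissible pair $(V+\gamma,\Phi_+)$, with error $E_+$, such that:*

1. *$E_+$ has order $2m-2$, and $\Phi_+-\Phi$ has order $m-1$;*
2. *$|E_+|_{r_+}\le(C_1-1)r_+^2$;*
3. *$\|\Phi_+-\Phi\|_{r_+}\le\varepsilon/m^2$.*

#### 5.2.3 Convergence of the algorithm

The pair $(V_0,\mathrm{Id})$ is admissible and its error $E_0$ has order 3. So $|E_0|_{r_0}\le r_0^2$ for some $r_0\le r_*$. We construct admissible pairs $(V_k,\Phi_k)$ such that $E_k$ has order $m_k$ and

$$|E_k|_{r_k}\le(C_1-1)r_k^2,\qquad\|\Phi_k-\mathrm{Id}\|_{r_k}\le\varepsilon\sum_{j<k}m_j^{-2}.$$

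Given $(V_k,\Phi_k)$, apply Proposition 5.3 to $(V_k+w_k,\Phi_k)$, whose error is $E_k+w_k\circ\xi_k$. Here $w_0=0$. For $k\ge1$, $w_k$ is an element of $\mathcal H_{m_k+1}$, to be chosen below, small enough that $|w_k\circ\xi_k|_{r_k}\le r_k^2$. This defines $(V_{k+1},\Phi_{k+1})$ with the required properties, and $V_{k+1}-V_k$ has order $m_k$.

The Taylor series of $V_k$ and $\Phi_k$ stabilize degree by degree, and their limits satisfy $(T+V)\circ\Phi=F(h)$ formally. The maps $\Phi_k$ converge uniformly on $B_{r_\infty}$, so $\Phi$ is real analytic, and it is symplectic. Since $\Phi$ commutes with $\iota$, one has $\Phi(x,0)=(\Delta(x),0)$, where $\Delta$ is an analytic germ tangent to the identity. Therefore

$$V(\Delta(x))=F(h(x,0)), \tag{5.6}$$

and $V$ is analytic. This proves the first assertion of the theorem.

It remains to choose $w_k$ for $k\ge1$. The integer $\mu=m_k+1$ is odd, so $[w_k]=0$ and $[w_k\circ\xi_k]$ has order $\mu+1$. By the linearity in Proposition 5.2,

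$$V_{k+1}=V_k+\gamma^0_k+w_k+O(|x|^{\mu+1}),$$

where $\gamma_k^0$ does not depend on $w_k$. All later corrections have order $m_{k+1}\geq\mu+1$. So $T+V$ has the same $\mu$-jet as $T+V_k+\gamma_k^0+w_k$.

Choose $w_k$ outside the null sets given by Proposition 4.2 for $H^0=T+V_k+\gamma^0_k$ and for the finitely many $l$ such that $\mu(l)\le\mu$. Every $l\geq 2$ occurs for $k$ large, so every polynomial integral of $T+V$ is trivial. $\Box$

### 5.3 Proof of Theorem 1.1

Apply Theorem 1.2 with a Diophantine $\omega\in(0,\infty)^n$, $T+V_0=h$ and $F(t)=t$. We obtain $\tilde H=T+V$ and $\Phi$ with $\tilde H\circ\Phi=h$.

For $c>0$ small, let $D$ be the image under $\Delta$ of the ellipsoid $\{h(x,0)<c\}$. It is analytically diffeomorphic to $\mathbb R^n$. By (5.6), $0\le V<c$ on $D$, and $V$ tends to $c$ at the boundary. Moreover $\Phi$ maps $\{h<c\}$ diffeomorphically onto $U=\{(x,p):x\in D,\ \tilde H<c\}$. Define

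$$H=\frac{T+V}{c-V}\qquad\text{on }T^*D .$$

This is a natural Hamiltonian. Its potential $V/(c-V)$ tends to $+\infty$ at the boundary of $D$. Let

$$\Theta(x,p)=\big(x,\ p/\sqrt{1+H(x,p)}\big).$$

From $T=cH-(1+H)V$ one gets

$$\tilde H\circ\Theta=\frac{cH}{1+H}. \tag{5.7}$$

Hence $\Theta$ is an analytic diffeomorphism from the whole of $T^*D$ onto $U$, with inverse $(x,p)\mapsto(x,(1-\tilde H/c)^{-1/2}p)$.

The map $\Theta$ sends each level of $H$ onto a level of $\tilde H$, and multiplies the restriction of the form $p\,dx$ by a constant. It therefore maps orbits to orbits. It also makes the Lagrangian submanifolds contained in the two levels correspond.

*Integrability.* The functions $J_j=I_j\circ\Phi^{-1}\circ\Theta$ are real analytic on $T^*D$ and independent on a dense open set. By (5.7), $H$ is a function of $\sum\omega_jJ_j$. The regular common levels of the $J_j$ are the preimages under $\Theta$ of Lagrangian tori contained in levels of $\tilde H$, so they are Lagrangian. Thus the $J_j$ commute with each other, and hence with $H$.

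*Polynomial integrals.* Let $K$ be a polynomial integral of $H$. Since $H$ is even in $p$, the even and odd parts of $K$ are integrals. We may thus assume that $K=\sum K^{(i)}$, where $K^{(i)}$ is homogeneous of degree $i$ in $p$, and $i\le l$, $i\equiv l \pmod 2$. Then

$$\tilde K:=(1-\tilde H/c)^{l/2}\,K\circ\Theta^{-1}=\sum_i(1-\tilde H/c)^{(l-i)/2}K^{(i)}$$

is a polynomial integral of $\tilde H$. By Theorem 1.2 it is a polynomial in $\tilde H$. By (5.7), $K=f(H)$ for a function $f$ analytic on $[0,\infty)$. On the fiber $x=0$, $H$ is a positive quadratic form and $K$ is a polynomial. So $f$ is a polynomial, and $K$ is trivial. $\Box$

## 6. Proof of Proposition 5.3

Let $\delta>0$, and set

$$\varrho_j=re^{-\delta-j/m}\quad(0\le j\le4),\qquad\zeta=C_1e^{-(m-2)\delta}.$$

Since $E$ has order $m$, the Schwarz lemma gives $|E|_{\varrho_0}\le\zeta\varrho_0^2$.

### 6.1 Homological equation

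**Resonant part.** Let $G=E+\gamma\circ\xi$, so that

$$(T+V+\gamma)\circ\Phi=F(h)+G .$$

The function $G$ is real, even in $p$, of order $m$, and $[G]=0$. The germ $\gamma$ has order 4, because $[E]$ has order 3 and contains only terms of even degree. Proposition 5.2, with $r'=\varrho_0$ and $\sigma=1/m$, gives

$$|G|_{\varrho_1}\le Cm^C\zeta\varrho_1^2. \tag{6.1}$$

**Non resonant part.** This is where the A condition is used. Since $F'(h)$ is resonant, $G/F'(h)$ has zero average. Let $G'$ be its Taylor polynomial of degree $2m-3$, and let $Y$ be the unique polynomial such that

$$LY=G',\qquad[Y]=0 .$$

Then $Y$ is real and of order $m$. It is odd in $p$, because $L$ exchanges even and odd functions of $p$. Moreover $G-F'(h)LY$ has order $2m-2$.

Decompose $G'$ by degree, and by Fourier modes $k$ for the action of $R_\theta$. There are at most $Cm^{n+1}$ pieces, all with $0<|k|\le2m$. Each piece is an average of $G/F'(h)$ over unitary maps, with a weight of modulus one, so it is bounded on $B_{\varrho_1}$ by $2|G|_{\varrho_1}$. Hence

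$$|Y|_{\varrho_1}\le Cm^C\Omega(2m)\zeta\varrho_1^2,$$

and Cauchy's estimate gives

$$|X_Y|_{\varrho_2}\le Cm^C\Omega(2m)\zeta\varrho_2. \tag{6.2}$$

### 6.2 Choice of the parameters

Take $\delta=\delta(m)$. Then $\varrho_4=r_+$ and

$$\Omega(2m)\zeta=\frac{C_1}{C_2m^{C_2}} .$$

The constants in (6.1), (6.2) and (6.3) below do not depend on $C_2$, $m$ or $r$. We can therefore fix $C_2$ so large that, for all $m\geq3$:

- the right-hand side of (6.1) is at most $\varrho_1^2$;
- the right-hand side of (6.2) is less than $\varrho_2-\varrho_3$;
- the right-hand side of (6.3) is at most $\varepsilon/m^2$.

### 6.3 Change of variables

By (6.2), the time one map $\varphi$ of $X_Y$ sends $B_{\varrho_3}$ into $B_{\varrho_2}$, and $|\varphi-\mathrm{Id}|_{\varrho_3}\le|X_Y|_{\varrho_2}$. It is real and symplectic, and it commutes with $\iota$ since $Y$ is odd in $p$. The map $\varphi-\mathrm{Id}$ has order $m-1$.

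Let $\Phi_+=\Phi\circ\varphi$. The pair $(V+\gamma,\Phi_+)$ is admissible, and $\Phi_+-\Phi$ has order $m-1$. As $|D\Phi|_r\le2$, Cauchy's estimates between $B_{\varrho_3}$ and $B_{\varrho_4}$ give

$$\|\Phi_+-\Phi\|_{\varrho_4}\le Cm^C\Omega(2m)\zeta, \tag{6.3}$$

which is property 3.

The new error is

$$E_+=(F(h)+G)\circ\varphi-F(h).$$

In its Lie series, $\{G,Y\}$ and all the terms containing at least two brackets with $Y$ have order $2m-2$. What remains is $G+\{F(h),Y\}=G-F'(h)LY$, which also has order $2m-2$. This gives property 1.

Finally,

$$|E_+|_{\varrho_4}\le2C_0\varrho_1^2+|G|_{\varrho_1}\le(2C_0+1)e^{6/m}\varrho_4^2\le(C_1-1)\varrho_4^2,$$

which is property 2. $\Box$
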